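\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rbar}{\bar{\mathbb{R}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Pfaffian chains and model completeness]{Failure of model completeness for the real exponential field with an unrestricted Pfaffian chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wilkie proved that the real field remains model complete when it is expanded by a Pfaffian chain restricted to a closed cube, or by the unrestricted exponential function. We show that this does not extend to unrestricted Pfaffian chains, even if they contain the exponential. Our first counterexample is an explicit chain of length seven on $\R^2$. Our second remains a counterexample after all abelian integrals are added to the language. We also show that Wilkie's theorem on restricted chains becomes false if the closed cube is replaced by the open cube. The proofs convert an existential definition into a linear relation between differential forms, and then rule out that relation.
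\end{abstract}

\keywords{Pfaffian functions, model completeness, o-minimality, real exponential field, functional transcendence}
\subjclass[2020]{03C10, 03C64, 12H05, 14P15}
\maketitle

\section{Introduction}\label{sec:intro}

Suppose that $U\subseteq\R^n$ is open. Following Khovanskii \cite{Kh}, we say that analytic functions $f_1,\ldots,f_l\colon U\to\R$ form a \emph{Pfaffian chain} if every first partial derivative of each $f_i$ is a polynomial in the coordinates and $f_1,\ldots,f_i$. We call the chain \emph{unrestricted} if $U=\R^n$. Let $\Rbar$ be the ordered field of real numbers. An expansion of $\Rbar$ is \emph{model complete} if every formula is equivalent in it to an existential formula.

Wilkie \cite{W96} proved model completeness in two cases. The first is the expansion of $\Rbar$ by the restrictions to $[0,1]^n$ of a Pfaffian chain defined near that cube, with constants for the coefficients of its differential equations. The second is the expansion by the unrestricted chain consisting of $\exp$ alone. He later showed that every unrestricted chain generates an o-minimal structure \cite{W99}. That proof takes closures of sets as well as projections, so it does not produce existential definitions. It leaves the question of whether the real exponential field, expanded by an arbitrary unrestricted Pfaffian chain, is model complete.

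Here we answer this question in the negative. Consider the entire function
\begin{equation}\label{eq:T}
T(u,a)=\int_0^u\int_0^{ax}e^{-x^4-y^4}\,dy\,dx .
\end{equation}

\begin{thm}\label{thm:main}
There is a Pfaffian chain $f_1,\ldots,f_7\colon\R^2\to\R$, with $f_1(u,a)=e^u$ and $f_7=T$, such that $(\Rbar,f_1,\ldots,f_7)$ is not model complete. This remains so if $\arctan$ and all real constants are added to the language.
\end{thm}

The chain is given in \eqref{eq:chain}. As $u\to\infty$, the function $T(u,a)$ tends to a multiple of the elliptic integral $\int_0^a(1+s^4)^{-1/2}ds$. This integral is therefore definable. We prove that no arc of its graph is existentially definable.

One might hope to restore model completeness for all chains at once by adding the classical special functions. Our second result shows that a large class of them does not suffice. We call a function $A$ on an open interval an \emph{algebro-exponential integral} if $A'=ke^{h}$, where $h$ and $k$ are real analytic algebraic functions. Examples are the error function, the exponential integral and all real abelian integrals. A partial function is put into the language by extending it by zero.

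\begin{thm}\label{thm:robust}
There is a Pfaffian chain of length eight on $\R^2$, containing the exponential of the first coordinate, with the following property. For every family $\cA$ of algebro-exponential integrals, the expansion of $\Rbar$ by the chain, the members of $\cA$ and all real constants is not model complete.
\end{thm}

The same argument shows that Wilkie's first theorem needs the values of the chain on the boundary of the cube.

\begin{thm}\label{thm:open}
There is a Pfaffian chain on $\R^2$ such that the expansion of $\Rbar$ by its restrictions to the open square $(0,1)^2$ is not model complete, even with all real constants.
\end{thm}

There has been much work on complements of sets defined by Pfaffian functions. Gabrielov \cite{G96} proved a general theorem in the restricted analytic case. Wilkie's o-minimality theorem was extended by Karpinski and Macintyre \cite{KM} and by Speissegger \cite{Sp}. Gabrielov \cite{G03} described complements in the unrestricted case by means of limits of one-parameter families. Lion and Speissegger \cite{LS} proved a theorem of the complement for projections of nested Rolle leaves. Each of the unrestricted results allows limits or new Pfaffian objects in the description of a complement. Theorem \ref{thm:main} shows that some such enlargement is necessary.

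We make two comments on the scope of our results. First, the presence of $\exp$ in the chain matters. By Miller's theorem \cite{Mi}, an o-minimal expansion of $\Rbar$ that is not polynomially bounded defines $\exp$, but the definition involves a limit. So a chain without $\exp$ may fail to be model complete simply because $\exp$ is missing. We believe that examples of that kind, built from the modular function, may already be known, and we claim no priority for them. Second, we do not decide whether the expansion of $\Rbar$ by \emph{all} unrestricted Pfaffian functions is model complete. The limit functions in our examples are themselves Pfaffian, for other chains.

The use of functional transcendence to exclude existential definitions is due to Bianconi \cite{Bi}, and was developed by Jones, Kirby and Servi \cite{JKS}. An earlier result in the same spirit is Risch's theorem on implicitly elementary integrals \cite{Ri}. Our passage from definitions to derivations is a variant of arguments in \cite{Ki,JKS}. Lemmas \ref{lem:ax} and \ref{lem:res} are standard parts of Ax's method \cite{Ax}, and the use of Maurer--Cartan equations for noncommutative groups follows Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. The function $T$ is a quartic analogue of the Gaussian integrals over triangles used in statistics (see \cite{Ow}).

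We proceed as follows. In Section \ref{sec:prelims}, we construct the chain and state the non-definability theorem behind all three results. In Section \ref{sec:exist}, we turn an existential definition into a linear relation between differential forms. In Section \ref{sec:indep}, we compute the differentials of these forms and prove the independence statement that we need. We complete the proofs in Section \ref{sec:proofs}.

\section{Setting and preliminaries}\label{sec:prelims}

\subsection{The chain}
Put $\rho(a)=(1+a^4)^{1/4}$ and
\[
E(w)=\int_0^w e^{-s^4}ds,\qquad G(w)=\int_0^w se^{-s^4}ds,\qquad B(a)=\int_0^a\frac{ds}{\rho(s)^2}.
\]
Whenever a pair $(u,a)$ is given, we write
\[
v=au,\qquad r=u\rho(a),\qquad\text{so that}\qquad r^4=u^4+v^4 .
\]

\begin{lemma}\label{lem:T}
The function $T$ in \eqref{eq:T} has the following properties.
\begin{itemize}
\item[(i)] $\partial T/\partial u=e^{-u^4}E(v)$ and $\partial T/\partial a=\rho(a)^{-2}G(r)$.
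\item[(ii)] $T(u,a)\to\frac{\sqrt\pi}{4}B(a)$ as $u\to\infty$.
\item[(iii)] $T$ is even in $u$, is odd in $a$, and vanishes when $ua=0$.
\item[(iv)] $T(u,a)+T(v,1/a)=E(u)E(v)$ for $u,a>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The first formula in (i) is immediate. For the second, substitute $s=x\rho(a)$ in $\partial T/\partial a=\int_0^u xe^{-x^4\rho(a)^4}dx$. Since $T(u,0)=0$, we obtain
\[
T(u,a)=\int_0^a\rho(s)^{-2}G(u\rho(s))\,ds .
\]
The function $G$ is even and bounded, vanishes at $0$, and tends to $\sqrt\pi/4$ at infinity. This gives (ii) and (iii). For (iv), cut the rectangle $[0,u]\times[0,v]$ along its diagonal.
\end{proof}

Define functions of $(u,a)\in\R^2$ by
\begin{equation}\label{eq:chain}
(f_1,\ldots,f_7)=\bigl(e^u,\ \rho(a)^{-1},\ e^{-u^4},\ e^{-v^4},\ E(v),\ G(r),\ T(u,a)\bigr).
\end{equation}
We have $r=u(1+a^4)f_2^3$, and
\begin{gather*}
df_1=f_1\,du,\quad df_2=-a^3f_2^5\,da,\quad df_3=-4u^3f_3\,du,\quad df_4=-4v^3f_4\,dv,\\
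df_5=f_4\,dv,\qquad df_6=rf_3f_4\,dr,\qquad df_7=f_3f_5\,du+f_2^2f_6\,da .
\end{gather*}
So \eqref{eq:chain} is an unrestricted Pfaffian chain.

\subsection{Existential sets}
Let $\Sigma=(0,\infty)\times(0,1)$. Note that $0<v<u$ when $(u,a)\in\Sigma$. Let $W$ be an open subset of $\Sigma$. Let $\cA$ be a family of algebro-exponential integrals which contains $E$ and $G$, both taken with domain $(0,\infty)$.

\begin{defn}
A \emph{basic set} for $(\cA,W)$ is a subset of some $\R^n$ defined by finitely many real polynomial equations and finitely many conditions of the forms
\[
z_j=e^{z_i},\qquad z_j=A(z_i)\quad(A\in\cA),\qquad z_j=T(z_i,z_{i'}).
\]
The second condition includes the requirement that $z_i$ lie in the domain of $A$. The third includes the requirement that $(z_i,z_{i'})\in W$. A set is \emph{$(\cA,W)$-existential} if it is a finite union of coordinate projections of basic sets.
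\end{defn}

This class contains the semialgebraic sets, and is closed under finite unions, finite intersections, products and projections. Suppose that we expand $\Rbar$ by total functions whose graphs are $(\cA,W)$-existential. By introducing a variable for each subterm of a formula, we see that every set existentially definable with parameters in this expansion is $(\cA,W)$-existential.

We will deduce our three theorems from the following.

\begin{thm}\label{thm:nondef}
Let $J\subseteq(0,\infty)$ be a nonempty open interval.
\begin{itemize}
\item[(i)] If $\cA=\{E,G,\arctan\}$ and $W=\Sigma$, then the graph of $B$ over $J$ is not $(\cA,W)$-existential.
\item[(ii)] If $\cA$ is arbitrary and $W=(0,\infty)\times(0,\frac12)$, then the graph of $t\mapsto T(t,\frac12)$ over $J$ is not $(\cA,W)$-existential.
\end{itemize}
\end{thm}

\subsection{Horizontal forms}\label{subsec:forms}
Let $L$ be a field of complex-valued meromorphic functions on an open interval with coordinate $t$, finitely generated over $\C$. Let $\Omega=\Omega_{L/\C}$ be its space of K\"ahler differentials. From now on, $d$ denotes the universal derivation $L\to\Omega$ and its extension to $\bigwedge^\bullet_L\Omega$. Thus $dx$ and $dy$ are linearly dependent over $L$ exactly when $x$ and $y$ are algebraically dependent over $\C$.

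We write $\partial$ for differentiation with respect to $t$. We do not assume that $\partial$ maps $L$ into itself. It is a derivation of the field $M$ of all meromorphic functions on the interval, and its field of constants is $\C$. In characteristic zero the map $M\otimes_L\Omega\to\Omega_{M/\C}$ is injective. So we may regard forms over $L$ as forms over $M$, and contract them with $\partial$.

We say that $\varphi\in\Omega$ is \emph{horizontal} if $\varphi(\partial)=0$ and $i_\partial d\varphi=0$. Let $\fh$ be the $\C$-vector space of horizontal forms, and let $\fc\subseteq\fh$ be the subspace of closed ones.

\begin{lemma}\label{lem:ax}
Horizontal forms that are linearly independent over $\C$ are linearly independent over $L$. In particular, $\bigwedge^2_\C\fh\to\bigwedge^2_L\Omega$ is injective.
\end{lemma}

\begin{proof}
The Lie derivative $i_\partial d+d\,i_\partial$ on $\Omega_{M/\C}$ sends $x\varphi$ to $(\partial x)\varphi$, for $x\in M$ and $\varphi\in\fh$. Suppose that the given forms satisfy a nontrivial relation $\sum x_j\varphi_j=0$ over $M$. Take one of minimal length, with $x_1=1$. Applying the Lie derivative gives the shorter relation $\sum(\partial x_j)\varphi_j=0$. Hence every $x_j$ lies in $\C$, a contradiction.
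\end{proof}

We call a form \emph{elementary} if it equals $dx+\sum_j c_j\,dy_j/y_j$ for some $x\in L$, $y_j\in L^\times$ and $c_j\in\C$. Fix a smooth projective variety $V$ with function field $L$.

\begin{lemma}\label{lem:res}
An elementary form that is regular on $V$ is zero. Moreover, if $dy/y=dx$ with $x\in L$ and $y\in L^\times$, then $x\in\C$.
\end{lemma}

\begin{proof}
Suppose that $dx+\sum c_j\,dy_j/y_j$ is regular. If $x$ had a pole along a prime divisor, then $dx$ would have a pole of order at least two there. The other terms have at most simple poles, so $x$ is constant. This also proves the second assertion.

Choose a basis of the additive group generated by the $c_j$, and replace the $y_j$ by suitable monomials in them. We may then assume that the $c_j$ are linearly independent over $\Q$. The residue $\sum c_j\operatorname{ord}(y_j)$ vanishes along every prime divisor. So each $y_j$ has no zeros or poles, and is constant.
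\end{proof}

\section{Existential definitions and linear relations}\label{sec:exist}

Let $J$ be an open interval. An \emph{instance} on $J$ is a symbol of one of the following kinds, in which the \emph{arguments} $w,u,a$ are real analytic functions on $J$.
\begin{itemize}
\item $(\exp;w)$. Its \emph{value} is $e^w$.
\item $(A;w)$, where $A$ is an algebro-exponential integral with a fixed presentation $A'=ke^h$, and $w(J)$ lies in the domain of $A$. Its value is $A(w)$. We say that it \emph{calls} the instance $(\exp;h(w))$.
\item $(T;u,a)$, where $(u,a)$ maps $J$ into $\Sigma$. Its value is $T(u,a)$. It calls the instances $(E;u)$, $(E;v)$ and $(G;r)$.
\end{itemize}
For $E$ and $G$ we take $h(w)=-w^4$, and for $B$ and $\arctan$ we take $h=0$. An \emph{$(\cA,W)$-instance} is an instance of $\exp$, an instance of a member of $\cA$, or an instance $(T;u,a)$ such that $(u,a)$ maps $J$ into $W$.

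A set of instances is \emph{saturated} if it contains every instance called by one of its members. The \emph{data} of an instance are its arguments and its value, together with $h(w)$ and $k(w)$ for $(A;w)$, and $\rho(a)$ and $B(a)$ for $(T;u,a)$.

Suppose that a field $L$ as in Subsection \ref{subsec:forms} contains the data of a saturated set. To the instances in that set we attach the following \emph{basic forms} in $\Omega$, according to their kind:
\begin{gather*}
d(e^w)-e^w\,dw,\qquad\qquad d(A(w))-k(w)e^{h(w)}\,dw,\\
d(T(u,a))-e^{-u^4}E(v)\,du-\rho(a)^{-2}G(r)\,da .
\end{gather*}
By the chain rule, all basic forms vanish on $\partial$.

\begin{propn}\label{prop:span}
Let $\iota_0$ be either $(B;t)$ or $(T;t,\frac12)$, and let $\phi(t)$ be its value. Suppose that the graph of $\phi$ over some nonempty open subinterval of $(0,\infty)$ is $(\cA,W)$-existential. Then there exist an open interval $J$, a finite saturated set $\cI$ of $(\cA,W)$-instances on $J$, and a field $L$ as in Subsection \ref{subsec:forms}, such that the following hold.
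\begin{itemize}
\item[(i)] The set $\cI$ contains the instances called by $\iota_0$, and $L$ contains the data of $\cI\cup\{\iota_0\}$.
\item[(ii)] The basic form of $\iota_0$ is an $L$-linear combination of the basic forms of the members of $\cI$.
\end{itemize}
\end{propn}

\begin{proof}
There is a basic set $S\subseteq\R^n$ on which $z_1>0$ and $z_2=\phi(z_1)$, and on which $z_1$ takes uncountably many values. The set $S$ is an analytic subset of an open subset of $\R^n$, so it is a countable union of connected analytic submanifolds. The function $z_1$ is nonconstant on one of them. Hence there are an open interval $J$ and an analytic map $z\colon J\to S$ with $z_1(t)=t$.

The conditions defining $S$ give finitely many $(\cA,W)$-instances whose arguments and values are coordinates of $z$. Add the instances called by $\iota_0$, and saturate, to obtain a finite set $\cI$. Let $y=(y_1,\ldots,y_N)$ list the coordinates of $z$ and the data of $\cI\cup\{\iota_0\}$. Put $K=\R(y)$ and $L=K\otimes_\R\C$. The Zariski closure $Z\subseteq\R^N$ of $y(J)$ is irreducible, and its function field is $K$.

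All the basic forms lie in $\Omega_{K/\R}$. Suppose that (ii) fails. Then there is an $\R$-derivation $\xi$ of $K$ on which the basic forms of $\cI$ vanish, and on which that of $\iota_0$ takes the value $1$. We regard $\xi$ as a rational vector field on $Z$. For all $t_0\in J$ outside a discrete set, $P=y(t_0)$ is a nonsingular point of $Z$ at which $\xi$ is regular.

Some of the data are related by identities $y_j=\nu(y_i)$, where $\nu$ is $\rho$ or one of the algebraic functions $h$ and $k$. We can choose $t_0$ so that these identities hold on all of $Z$ near $P$. Indeed, if $y_i$ is constant, then both coordinates are constant on $Z$. Otherwise, let $Q$ be an irreducible polynomial with $Q(w,\nu(w))=0$. Then $Q(y_i,y_j)$ vanishes on $Z$, and its derivative in the second variable is nonzero at $P$ for $t_0$ outside a discrete set. The implicit function theorem gives the claim.

Let $y^*(s)$, for small real $s$, be the trajectory of $\xi$ in $Z$ with $y^*(0)=P$. We use a star for the value of any coordinate along it. We claim that, for every member of $\cI$, the starred value is obtained by applying the corresponding function to the starred arguments. This is true at $s=0$.

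For $(\exp;w)$, with value $X$, the vanishing of the basic form on $\xi$ says that $(X^*)'=X^*(w^*)'$. Hence $X^*=e^{w^*}$. For $(A;w)$, it follows that the starred value has derivative $k(w^*)e^{h(w^*)}(w^*)'$, so it equals $A(w^*)$. Given these two cases, the same argument and Lemma \ref{lem:T}(i) prove the claim for $(T;u,a)$.

The polynomial equations defining $S$ hold on $Z$, and the conditions on domains are open. Therefore $z^*(s)\in S$ for small $s$, and so $z_2^*=\phi(z_1^*)$. Differentiating at $s=0$, we find that the basic form of $\iota_0$ vanishes on $\xi$ at $P$. This contradicts the choice of $\xi$.
\end{proof}

\section{Structure equations and independence}\label{sec:indep}

Throughout this section, $L$ contains the data of a finite saturated set of instances, and all instances mentioned belong to that set.

\subsection{The horizontal form of an instance}
We first correct the basic forms so that they become horizontal. To $(\exp;w)$ we attach the closed form
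\[
\alpha(w)=\frac{d(e^w)}{e^w}-dw .
\]
This expression is additive in $w$. By Lemma \ref{lem:res}, we have $\alpha(w)=\alpha(w')$ only if $w-w'$ is constant, and $\alpha(w)=0$ only if $w$ is constant. To $(A;w)$ we attach
\[
\beta_{A,w}=d(A(w))-k(w)e^{h(w)}\,dw-A(w)\,\alpha(h(w)).
\]
This form is zero if $w$ is constant. We use the abbreviations
\begin{gather*}
\e_w=\alpha(-w^4),\qquad \beta_w=\beta_{E,w},\qquad \delta_w=\beta_{G,w},\qquad \pi_w=e^{-w^4}dw,\\
\omega_a=\rho(a)^{-2}da,\qquad \theta_a=d(B(a))-\omega_a .
\end{gather*}
As $\rho(a)$ is algebraic over $\C(a)$, the form $\omega_a$ is closed. So $\theta_a\in\fc$. Finally, to $(T;u,a)$ we attach
\begin{equation}\label{eq:gamma}
\gamma_{u,a}=D(T(u,a))-E(v)\pi_u-G(r)\omega_a-E(u)\beta_v-B(a)\delta_r ,
\end{equation}
where $D$ is the operator $\varphi\mapsto d\varphi-\e_r\wedge\varphi$. Note that $\e_r=\e_u+\e_v$ and $D^2=0$.

\begin{lemma}\label{lem:MC}
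We have
\begin{align}
d\beta_{A,w}&=\alpha(h(w))\wedge\beta_{A,w},\label{eq:dbeta}\\
d\gamma_{u,a}&=\e_r\wedge\gamma_{u,a}+\beta_v\wedge\beta_u+\delta_r\wedge\theta_a .\label{eq:dgamma}
\end{align}
The forms $\alpha(w)$, $\beta_{A,w}$ and $\gamma_{u,a}$ are horizontal.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha(h(w))$ and $\pi=k(w)e^{h(w)}dw$. Since $h(w)$ and $k(w)$ are algebraic over $\C(w)$, their differentials are multiples of $dw$. Hence $d\pi=\alpha\wedge\pi$, and
\[
d\beta_{A,w}=-\alpha\wedge\pi-d(A(w))\wedge\alpha=\alpha\wedge\beta_{A,w}.
\]

For \eqref{eq:dgamma}, we use the identities
\begin{gather*}
d(E(w))=\pi_w+\beta_w+E(w)\e_w\qquad(w=u,v),\\
d(G(r))=r\pi_r+\delta_r+G(r)\e_r,\qquad d(B(a))=\omega_a+\theta_a .
\end{gather*}
Together with $d\pi_u=\e_u\wedge\pi_u$ and \eqref{eq:dbeta}, they give
\begin{align*}
D(E(v)\pi_u)&=(\pi_v+\beta_v)\wedge\pi_u, & D(G(r)\omega_a)&=(r\pi_r+\delta_r)\wedge\omega_a,\\
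D(E(u)\beta_v)&=(\pi_u+\beta_u)\wedge\beta_v, & D(B(a)\delta_r)&=(\omega_a+\theta_a)\wedge\delta_r .
\end{align*}
Now $r\,dr\wedge\omega_a=u\,du\wedge da=du\wedge dv$, so $\pi_v\wedge\pi_u+r\pi_r\wedge\omega_a=0$. The four expressions therefore sum to $\beta_u\wedge\beta_v+\theta_a\wedge\delta_r$. Applying $D$ to \eqref{eq:gamma} gives \eqref{eq:dgamma}.

The forms $\alpha(w)$, $\beta_{A,w}$, $\theta_a$ and $\gamma_{u,a}$ all vanish on $\partial$. Their differentials are sums of products of forms that vanish on $\partial$. So they are horizontal.
\end{proof}

\begin{cor}\label{cor:const}
In the situation of Proposition \ref{prop:span}, the horizontal form attached to $\iota_0$ is a $\C$-linear combination of those attached to the members of $\cI$.
\end{cor}

\begin{proof}
The basic form of $(\exp;w)$ is $e^w\alpha(w)$. For any other instance, the basic and horizontal forms differ by an $L$-linear combination of the horizontal forms of the instances that it calls, directly or indirectly. So Proposition \ref{prop:span} gives the assertion with coefficients in $L$. Lemma \ref{lem:ax} allows us to take them in $\C$.
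\end{proof}

\subsection{Independence modulo closed forms}
Recall that the arguments of instances of $E$ and $G$ are positive functions.

\begin{propn}\label{prop:indep}
Consider the forms $\beta_w$ and $\delta_w$ attached to the instances of $E$ and $G$ with nonconstant argument. Taken together, they are linearly independent over $\C$ modulo $\fc$.
\end{propn}

\begin{proof}
Suppose that a linear combination $\varphi$ of these forms is closed. Group its terms according to the form $\lambda=\e_w$, which is nonzero. Then $\varphi=\sum_\lambda\varphi_\lambda$, and $d\varphi_\lambda=\lambda\wedge\varphi_\lambda$ by \eqref{eq:dbeta}.

We first separate the groups. Choose a linear functional $\ell$ on $\fh$ such that the finitely many numbers $\ell(\lambda)$ are distinct and nonzero. By Lemma \ref{lem:ax}, we can regard $d$ as a map from the span of the $\varphi_\lambda$ and the $\lambda$ to $\bigwedge^2_\C\fh$. Let $\Lambda$ be its composition with contraction by $\ell$, and put
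\[
\psi_\lambda=\varphi_\lambda-\frac{\ell(\varphi_\lambda)}{\ell(\lambda)}\,\lambda .
\]
Then $\Lambda\psi_\lambda=\Lambda\varphi_\lambda=\ell(\lambda)\psi_\lambda$, and $\sum_\lambda\ell(\lambda)\psi_\lambda=\Lambda\varphi=0$. As the eigenvalues are distinct and nonzero, each $\psi_\lambda$ is zero. So $\varphi_\lambda\in\C\lambda$ for every $\lambda$.

Now fix $\lambda$, and write
\[
\varphi_\lambda=\sum_{j=1}^n\bigl(b_{j,1}\beta_{w_j}+b_{j,2}\delta_{w_j}\bigr)=c\lambda ,
\]
where the $w_j$ are distinct, and an absent term is given the coefficient zero. Put $x=w_1^4$ and $X=e^{-x}$, so that $\lambda=dX/X+dx$. Since $\e_{w_j}=\lambda$, we have $w_j^4=x+\kappa_j$ for real constants $\kappa_j$. These constants are distinct, because the $w_j$ are distinct and positive. Put
\[
Y=X^{-1}\Bigl(c+\sum_j\bigl(b_{j,1}E(w_j)+b_{j,2}G(w_j)\bigr)\Bigr).
\]
The equation $\varphi_\lambda=c\lambda$ becomes
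\[
dY-Y\,dx=\sum_j e^{-\kappa_j}(b_{j,1}+b_{j,2}w_j)\,dw_j .
\]
The right-hand side is a multiple of $dx$. So $Y$ is algebraic over $\C(x)$, and
\begin{equation}\label{eq:ode}
\frac{dY}{dx}-Y=\sum_j\frac{e^{-\kappa_j}\,(b_{j,1}w_j+b_{j,2}w_j^2)}{4(x+\kappa_j)} .
\end{equation}

Taking a normalized trace, we obtain a solution of \eqref{eq:ode} in the field $F=\C(x,w_1,\ldots,w_n)$. By Kummer theory, the monomials $\prod_j w_j^{m_j}$ with $0\le m_j\le3$ form a basis of $F$ over $\C(x)$. The derivation $d/dx$ preserves the line spanned by each of them. Fix $j$ and $m\in\{1,2\}$, and put $s=x+\kappa_j$. The coefficient $R\in\C(s)$ of $w_j^m$ in our solution satisfies
\[
R'+\frac{m}{4s}R-R=\frac{e^{-\kappa_j}b_{j,m}}{4s}.
\]
A pole of $R$ at a nonzero point would give a pole on the left. A pole of order $q\ge1$ at $0$ would give one of order $q+1$, since $m/4\ne q$. So $R$ is a polynomial. The right-hand side tends to zero at infinity, and this forces $R=0$. Hence $b_{j,m}=0$.
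\end{proof}

\section{Completing the proofs}\label{sec:proofs}

\subsection{Non-definability}
We start with the simpler part of Theorem \ref{thm:nondef}. In both parts, $(T;u_i,a_i)$ runs over the distinct instances of $T$ in $\cI$. We write $v_i$ and $r_i$ for the associated functions, and $\gamma_i=\gamma_{u_i,a_i}$. Since $v_i<u_i$, the unordered pair $\{u_i,v_i\}$ has two elements and determines $i$.

\begin{proof}[Proof of Theorem \ref{thm:nondef}(ii)]
Suppose that the graph is $(\cA,W)$-existential. Apply Proposition \ref{prop:span} and Corollary \ref{cor:const} with $\iota_0=(T;t,\frac12)$. There are constants $c_i$ such that $\gamma_{t,1/2}-\sum c_i\gamma_i$ is a $\C$-linear combination of forms $\alpha(w)$ and $\beta_{A,w}$.

Apply $d$. By Lemmas \ref{lem:MC} and \ref{lem:ax}, the result is an identity in $\bigwedge^2\fh$. The forms $\alpha(w)$ and $\theta_a$ lie in $\fc$, so its image in $\bigwedge^2(\fh/\fc)$ reads
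\[
\beta_{t/2}\wedge\beta_t=\sum_i c_i\,\beta_{v_i}\wedge\beta_{u_i}.
\]
By Proposition \ref{prop:indep}, we have $\{u_i,v_i\}=\{t,t/2\}$ for some $i$. Then $a_i=\frac12$. This is impossible, as $(u_i,a_i)$ takes values in $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondef}(i)]
Suppose that the graph is $(\cA,W)$-existential, and apply Proposition \ref{prop:span} with $\iota_0=(B;t)$. The horizontal form of $\iota_0$ is $\theta_t$. Let $\fa\subseteq\fc$ be the $\C$-span of the forms $\alpha(w)$ and $\beta_{\arctan,w}$ attached to members of $\cI$. Every element of $\fa$ is elementary.

Each $\omega_a$ is the pull-back, by a rational map, of the regular differential $dx/y$ on the elliptic curve $y^2=1+x^4$. It is therefore regular on $V$. So Lemma \ref{lem:res} shows that, for constants $c_a$,
\begin{equation}\label{eq:ell}
\sum_a c_a\theta_a\in\fa\quad\Longrightarrow\quad\sum_a c_a\omega_a=0 .
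\end{equation}
In particular, $\theta_t\notin\fa$.

Let $\mathfrak b$ be the $\C$-span of the forms $\beta_w$ and $\delta_w$ attached to members of $\cI$. By Corollary \ref{cor:const}, there are constants $c_i$ with
\begin{equation}\label{eq:rel}
\theta_t-\sum_i c_i\gamma_i\in\fa+\mathfrak b .
\end{equation}
We claim that $\sum c_i\gamma_i\in\fa+\mathfrak b$. This will finish the proof. Indeed, $\theta_t$ is closed, and $\mathfrak b\cap\fc=0$ by Proposition \ref{prop:indep}. So the claim gives $\theta_t\in\fa$, a contradiction.

To prove the claim, apply $d$ to \eqref{eq:rel} and pass to $\bigwedge^2(\fh/\fa)$. By Lemma \ref{lem:MC},
\[
\sum_i c_i\bigl(\beta_{v_i}\wedge\beta_{u_i}+\delta_{r_i}\wedge\theta_{a_i}\bigr)=0 .
\]
By Proposition \ref{prop:indep}, the sum of $\fc/\fa$ and the lines spanned by the nonzero $\beta_w$ and $\delta_w$ is direct in $\fh/\fa$. We draw two conclusions. First, $c_i=0$ whenever $u_i$ and $v_i$ are both nonconstant. Second, for each nonconstant function $r$, we have $\sum_{r_i=r}c_i\theta_{a_i}\in\fa$. By \eqref{eq:ell} and contraction with $\partial$, this gives
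\begin{equation}\label{eq:cancel}
\sum_{r_i=r}c_i\omega_{a_i}=0\qquad\text{and}\qquad\sum_{r_i=r}c_iB(a_i)\in\C .
\end{equation}

If $u_i$ and $v_i$ are both constant, then $\gamma_i=0$. So we need only consider those $i$ for which exactly one of them is constant. For these, $r_i$ is nonconstant. Fix its value $r$, and let $D$ be the operator in \eqref{eq:gamma}.

If $u_i$ is constant, then $\pi_{u_i}=0$ and
\[
\gamma_i=D(T(u_i,a_i))-E(u_i)\beta_{v_i}-G(r)\omega_{a_i}-B(a_i)\delta_r .
\]
If $v_i$ is constant, then $\beta_{v_i}=0$ and $\e_{u_i}=\e_r$. Hence $\pi_{u_i}=D(E(u_i))-\beta_{u_i}$, and
\[
\gamma_i=D\bigl(T(u_i,a_i)-E(v_i)E(u_i)\bigr)+E(v_i)\beta_{u_i}-G(r)\omega_{a_i}-B(a_i)\delta_r .
\]
In each case the second term has a constant coefficient, so it lies in $\mathfrak b$. Summing and using \eqref{eq:cancel}, we find an element $H\in L$ such that
\[
\sum_{r_i=r}c_i\gamma_i\in DH+\mathfrak b .
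\]
Contraction with $\partial$ gives $\partial H=0$. So $H$ is constant, and $DH=-H\e_r\in\fa$. Summing over $r$ proves the claim.
\end{proof}

\subsection{The main theorems}
In each case we exhibit a set that is definable without parameters, but is not existentially definable even with parameters. Since $E$ is odd and $G$ is even, their graphs over all of $\R$ are $(\cA,W)$-existential. Hence so are the graphs of $f_1,\ldots,f_6$, for every choice of $\cA$ and $W$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the chain \eqref{eq:chain}, and let $\cA=\{E,G,\arctan\}$. Parts (iii) and (iv) of Lemma \ref{lem:T} express every value of $T$ in terms of $E$ and the restriction of $T$ to $\Sigma$; in particular, $T(u,1)=E(u)^2/2$. So the graph of $T$ is $(\cA,\Sigma)$-existential. It follows that every existentially definable set is $(\cA,\Sigma)$-existential. By Lemma \ref{lem:T}(ii), the graph of $\frac{\sqrt\pi}{4}B$ is definable. By Theorem \ref{thm:nondef}(i), it is not existentially definable.
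\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:robust}]
Put $\sigma(y)=1/(2+e^y)$. This function maps $\R$ onto $(0,\frac12)$ and satisfies $\sigma'=2\sigma^2-\sigma$. Hence
\[
\sigma(y),\ f_1(u,\sigma(y)),\ \ldots,\ f_7(u,\sigma(y))
\]
is a Pfaffian chain on $\R^2$. Add $E$ and $G$ to the given family $\cA$, and let $W=(0,\infty)\times(0,\frac12)$. By Lemma \ref{lem:T}(iii), the graphs of all functions in the language are $(\cA,W)$-existential. The function
\[
T(t,\tfrac12)=\lim_{y\to-\infty}f_7(t,\sigma(y))
\]
is definable. By Theorem \ref{thm:nondef}(ii), it is not existentially definable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Take the chain $f_1(u,y/2),\ldots,f_7(u,y/2)$. Its restrictions to $(0,1)^2$, extended by zero, have graphs that are $(\{E,G\},W)$-existential, with $W$ as in the previous proof. Letting $y\to1$ from below defines $T(t,\frac12)$ for $0<t<1$. Theorem \ref{thm:nondef}(ii) shows that this function is not existentially definable.
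\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem{Bi} R.~Bianconi, \emph{Nondefinability results for expansions of the field of real numbers by the exponential function and by the restricted sine function}, J. Symbolic Logic \textbf{62} (1997), 1173--1178.

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{G96} A.~Gabrielov, \emph{Complements of subanalytic sets and existential formulas for analytic functions}, Invent. Math. \textbf{125} (1996), 1--12.

\bibitem{G03} A.~Gabrielov, \emph{Relative closure and the complexity of Pfaffian elimination}, Discrete and Computational Geometry, Algorithms Combin., vol.~25, Springer, Berlin, 2003, pp.~441--460.

\bibitem{JKS} G.~Jones, J.~Kirby, and T.~Servi, \emph{Local interdefinability of Weierstrass elliptic functions}, J. Inst. Math. Jussieu \textbf{15} (2016), 673--691.

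\bibitem{KM} M.~Karpinski and A.~Macintyre, \emph{A generalization of Wilkie's theorem of the complement, and an application to Pfaffian closure}, Selecta Math. (N.S.) \textbf{5} (1999), 507--516.

\bibitem{Kh} A.~G. Khovanskii, \emph{Fewnomials}, Translations of Mathematical Monographs, vol.~88, American Mathematical Society, Providence, RI, 1991.

\bibitem{Ki} J.~Kirby, \emph{Exponential algebraicity in exponential fields}, Bull. Lond. Math. Soc. \textbf{42} (2010), 879--890.

\bibitem{LS} J.-M. Lion and P.~Speissegger, \emph{The theorem of the complement for nested sub-Pfaffian sets}, Duke Math. J. \textbf{155} (2010), 35--90.

\bibitem{Mi} C.~Miller, \emph{Exponentiation is hard to avoid}, Proc. Amer. Math. Soc. \textbf{122} (1994), 257--259.

\bibitem{Ow} D.~B. Owen, \emph{Tables for computing bivariate normal probabilities}, Ann. Math. Statist. \textbf{27} (1956), 1075--1090.

\bibitem{Ri} R.~H. Risch, \emph{Implicitly elementary integrals are elementary}, Proc. Amer. Math. Soc. \textbf{57} (1976), 1--7.

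\bibitem{Sp} P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

\bibitem{W96} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\bibitem{W99} A.~J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

\end{thebibliography}

\end{document}
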